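# Approximating multi-level Steiner trees within 2.432, and Steiner trees within 1.345

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time 2.432-approximation for the multi-level Steiner tree problem with any number of levels. The previous ratio was $e\ln 4+\varepsilon\approx3.768$. We also improve the best known ratio for every fixed number of levels. This includes one level, the classical Steiner tree problem, where we lower the ratio from $\ln4+\varepsilon\approx1.386$ to $1.345$. Both results use a local search whose moves may contain unboundedly many terminals.

## 1. Introduction

In the *multi-level Steiner tree* problem (MLST) of Ahmed et al. [1], we are given a connected graph on a vertex set $V$, positive rational edge lengths, and terminal sets $T_\ell\subseteq\dots\subseteq T_1$. We seek nested trees $E_\ell\subseteq\dots\subseteq E_1$, with $E_i$ spanning $T_i$, that minimize the sum of their lengths. The case $\ell=1$ is the Steiner tree problem.

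We treat the more general *quality-of-service* (QoS) problem. It has a root $r$, a set $R\subseteq V\setminus\{r\}$ of $n\ge1$ terminals, and rational rates $w(v)>0$ for $v\in R$. A solution is a tree spanning $R\cup\{r\}$. Each edge costs its length times the largest rate of a terminal that it separates from $r$. MLST is the case $r\in T_\ell$ and $w(v)=\max\{i:v\in T_i\}$. We write OPT for the optimal cost.

### Previous results

Let $\rho$ be the approximation ratio of a Steiner tree algorithm.

- **One level.** The best known ratio is $\rho=\ln4+\varepsilon$, due to Byrka, Grandoni, Rothvoß and Sanità [3]. Other proofs appear in [6, 12], and recent work such as [10] still uses this bound.
- **A fixed number of levels.** The main theorem of [1] gives ratio $t_\ell\rho$, where $t_\ell$ is the value of a linear program. It grows from $t_2=4/3$ and $t_3=3/2$ to $t_{100}\approx2.351$. See also the overview in [5].
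- **Any number of levels.** Charikar, Naor and Schieber [4] obtain $e\rho\approx3.768$. Karpinski, Măndoiu, Olshevsky and Zelikovsky [9] obtained $3.802$ when $\rho$ was $1.549$. In [1] this is rescaled to $2.454\rho$, which, even taken at face value, is above $3.40$.

### New results

Let $H_j=1+\frac12+\dots+\frac1j$ and $H_0=0$. All our algorithms are deterministic and run in polynomial time for every fixed $\varepsilon>0$. The exponents are large, and we make no claim of practicality.

**Theorem 1.**

(a) *The QoS problem, and hence MLST with any number of levels, has a $(\beta+\varepsilon)$-approximation, where*
$$\beta=\frac{9\ln3-2}{8\ln(3/2)}<2.432 .$$

(b) *For fixed $\ell$, MLST has a $\big((H_2+\dots+H_{\ell+1})/\ell+\varepsilon\big)$-approximation.*

**Theorem 2.** *The Steiner tree problem has an $(\alpha+\varepsilon)$-approximation, where*
$$\alpha=\ln4-\frac12+2\ln\frac{3}{1+\ln4}<1.3441 .$$

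The table compares the ratios, rounded and with $\varepsilon$ omitted.

| levels | 1 | 2 | 3 | 4 | 5 | 6 | 10 | 100 | any |
|---|---|---|---|---|---|---|---|---|---|
| previous | 1.386 | 1.848 | 2.079 | 2.260 | 2.375 | 2.465 | 2.684 | 3.259 | 3.768 |
| new | 1.344 | 1.667 | 1.806 | 1.925 | 2.030 | 2.124 | 2.424 | 2.432 | 2.432 |

### Method

We use non-oblivious local search, following Traub and Zenklusen [12]. Each terminal has a *prize*, which is a decrease in potential that is guaranteed if the terminal is reconnected. The difficulty is to prevent terminals from relying on one another cyclically. In [12] this is done by an exchange argument on a witness tree, with moves of bounded size.

We instead keep the terminals ordered and hang each new tree from its earliest terminal. This forfeits the prizes of a bounded number of terminals. Our main tool, Theorem 3, finds a profitable tree for which the forfeit is negligible.

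With many levels, this lets a single move contain a long high-rate path together with the low-rate terminals attached to it. With one level, it lets the remaining terminals of an old component connect to *any* of its reconnected terminals. That freedom is what takes the ratio below $\ln4$.

## 2. The local search scheme

We work in the shortest-path metric $d$ on $V$.

A *network* $N$ is a finite rooted tree whose nodes are placed at points of $V$, possibly with repetitions. It *serves* a set $R(N)\subseteq R$, and each served terminal is assigned to one node placed at it. The length of an edge is the distance between its ends. Its *rate* is the largest rate served below it, or $0$ if there is none. The cost $c(N)$ is the sum of length times rate over all edges.

We use three elementary facts.

- **(N1)** Suppose some metric edges carry nominal rates, and each $v\in R$ is joined to $r$ by edges of nominal rate at least $w(v)$. Then we can find a solution of at most the nominal cost. To do so, replace the edges by shortest paths, keep the largest rate on each graph edge, and take a maximum-rate spanning forest.
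- **(N2)** Deleting useless leaves and shortcutting reduces a network to $O(n)$ nodes without increasing its cost. Using edges of length zero, we can also make it *binary*: each node has at most two children, and the served terminals are exactly the leaves.
- **(N3)** Re-rooting a network at a served terminal of largest rate does not increase its cost. The only edges that are reversed already have the largest rate.

Given prizes $\pi:R\to\mathbb Q_{\ge0}$, let $\pi(N)$ be the total prize of $R(N)$, and let $\hat\pi(N)$ be its largest prize. Call $N$ **$K$-usable** if $R(N)\neq\emptyset$ and
$$\text{the root of $N$ is placed at $r$,}\qquad\text{or}\qquad \pi(N)\ge K\hat\pi(N).$$

**Theorem 3.** *Fix $\varepsilon\in(0,1/4)$ and $K,\Lambda,\ell\ge1$, and put $\delta=\varepsilon/10$. Suppose the rates lie in $[1,\Lambda]$ and take at most $\ell$ values. There is a polynomial-time algorithm that, whenever $\pi(R)\ge(1+\varepsilon)\mathrm{OPT}$, finds a $K$-usable network $N$ with*
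$$c(N)\le\pi(N)\qquad\text{and}\qquad \pi(N)\ge\delta\pi(R)/n .$$

We prove this in Section 3 and apply it through the next lemma.

**Lemma 4.** *In the setting of Theorem 3, fix a rational $a\ge1$. Suppose there is a class of polynomial-size states, each with a potential $\Psi\ge0$, for which the following can be done in polynomial time.*

- **(S1)** *Produce a state with $\Psi\le n\,\mathrm{OPT}$.*
- **(S2)** *From a state, compute prizes $\pi$ and a solution of cost at most $\pi(R)$.*
- **(S3)** *From a state and a network $N$ that is $K$-usable for its prizes, compute a state of potential at most $\Psi-(1-\varepsilon)\pi(N)+a\,c(N)$.*

*Then a solution of cost at most $a\frac{1+\varepsilon}{1-2\varepsilon}\mathrm{OPT}$ can be found in polynomial time.*

*Proof.* Start with (S1). Repeatedly run the algorithm of Theorem 3 with prizes $\pi'=(1-2\varepsilon)\pi/a$, and apply (S3) to its output. Stop when it fails, or after $\lfloor n^2/(\varepsilon\delta)\rfloor+1$ steps. Return the best solution seen.

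Suppose that $\pi'(R)\ge(1+\varepsilon)\mathrm{OPT}$ in every state visited. Then no call fails, and each output satisfies $a\,c(N)\le(1-2\varepsilon)\pi(N)$. So each step lowers $\Psi$ by at least $\varepsilon\pi(N)\ge\varepsilon\delta\,\mathrm{OPT}/n$. This makes $\Psi$ negative, a contradiction.

Hence some state has $\pi'(R)<(1+\varepsilon)\mathrm{OPT}$, and its solution meets the bound. ∎

In the applications we round $a$ up slightly to a rational and rescale $\varepsilon$ at the end.

## 3. Proof of Theorem 3

Let $\Pi=\pi(R)$. First discard all terminals of prize less than $\delta\Pi/n$. This loses at most $\delta\Pi$ in total.

It now suffices to find a *good* network, meaning a $K$-usable one with $c(N)\le\pi(N)$. The algorithm will *test* various networks, and it stops as soon as one is good.

Write $\operatorname{net}(N)=c(N)-\pi(N)$. If $N$ is not good and all its prizes are at most $\eta$, then
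$$\operatorname{net}(N)\le0\ \Longrightarrow\ c(N)\le\pi(N)\le K\eta .\tag{1}$$
In particular, such a network has $\operatorname{net}(N)\ge-K\eta$.

Define the following constants, in this order:
$$\Gamma=(2\Lambda+1)K,\qquad \theta=\lceil3\ell\Gamma/\delta\rceil,\qquad M=\theta^{\lceil1/\delta\rceil},$$
$$K_1=K/\delta,\qquad \kappa=\lceil2\Gamma M/\delta\rceil,\qquad m_0=\lceil3\ell(\kappa+2K_1M)\rceil .$$

### 3.1 Strands and gluing

A *type* is a tuple $(x,y,\lambda,\eta)$, where $x,y\in V$, $\lambda$ is a terminal rate, and $\eta$ is a prize or $0$.

A *strand* of this type is a network with its root at $y$ and a marked node, the *port*, at $x$. It may serve only terminals of rate at most $\lambda$ and prize at most $\eta$. The path from the port to the root is the *spine*. In the cost of a strand, every spine edge has rate $\lambda$.

Deleting the spine edges leaves one network rooted at each spine node, called the *bush* of that node. Thus
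$$\operatorname{net}(S)=\lambda\cdot(\text{length of the spine})+\sum_{\text{bushes }B}\operatorname{net}(B).$$

A *skeleton* is a strand in which every edge $e$ is also given a nominal rate $\lambda_e\le\lambda$, chosen from the terminal rates. Each $\lambda_e$ must be at least the rate of $e$, and nominal rates must not increase away from the root.

We want to substitute a strand for each edge of a skeleton. These strands may serve the same terminals. The next lemma shows that we can nevertheless count all their prizes, up to a small error.

**Lemma 5 (gluing).** *Let $A$ be a skeleton of type $(x,y,\lambda,\eta)$ with $m$ edges. Let $\eta'\le\eta$ be smaller than every prize served by $A$. For each edge $e$ of $A$, with lower end at $x_e$ and upper end at $y_e$, let $S_e$ be a strand of type $(x_e,y_e,\lambda_e,\eta')$.*

*In polynomial time we can find either a good network or a strand $S$ of type $(x,y,\lambda,\eta)$ with*
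$$\operatorname{net}(S)\le\sum_e\operatorname{net}(S_e)-\pi(A)+m\Gamma\eta' .$$

*Proof.* In every $S_e$, empty each bush of positive net cost and test the other bushes. Suppose none is good. By (1), each remaining bush costs at most $K\eta'$. Since rates are at least $1$, each of its terminals is within distance $K\eta'$ of its root.

We build $S$ starting from its root. Process the edges of $A$ in order of non-increasing $\lambda_e$, with ancestors first in case of ties. The port of $S_e$ will represent the lower end of $e$. So when $e$ is processed, its upper end is already represented. Edges of $S_e$ keep their rates as nominal rates. There are two cases.

*Case 1: no terminal of $S_e$ is served yet.* Attach $S_e$ by identifying its root with the node that represents the upper end of $e$.

*Case 2: some terminal of $S_e$ is already served.* Walk up the spine from the port to the first node $z$ whose bush contains such a terminal. That terminal also lies in the bush of a spine node $z'$ of a strand attached earlier. Hence $d(z,z')\le2K\eta'$.

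Let $N$ consist of the spine of $S_e$ from $z$ to its root, together with all bushes on it, including that of $z$. Test $N$ as an ordinary network. If it is not good, then $\operatorname{net}(N)\ge-K\eta'$. This part contributes at least $\operatorname{net}(N)$ to $\operatorname{net}(S_e)$.

Delete this part, keeping only the node $z$, and attach $z$ below $z'$ by an edge of nominal rate $\lambda_e$. What we have attached serves no terminal that was already served. Its nominal net cost is at most
$$\operatorname{net}(S_e)+K\eta'+2\Lambda K\eta'=\operatorname{net}(S_e)+\Gamma\eta'.$$

In both cases, the processing order ensures that every retained spine node of $S_e$ is joined to the root by edges of nominal rate at least $\lambda_e$. This includes the port of $S_e$.

Finally, assign the terminals and the port of $A$ to the nodes that represent them. These terminals have prizes above $\eta'$, so they were not served before. The actual rates in $S$ are at most the nominal rates, and the bound follows. ∎

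### 3.2 The algorithm

Keep a table with one strand for each type. Initially, the entry for $(x,y,\lambda,\eta)$ is the single edge $xy$, serving no terminal.

In one *round*, go through every skeleton with at most $m_0$ edges, of every type, and every admissible $\eta'$. Apply Lemma 5, taking the strands $S_e$ from the table. Store the result if its net cost is smaller than that of the current entry. As in (N2), entries are kept at $O(n)$ nodes.

After $n(n+1)$ rounds, test every entry as an ordinary network. Forgetting the port does not increase the cost.

Since $m_0$ is constant, the running time is polynomial. It remains to show that some test succeeds. Suppose, for a contradiction, that none does. The constructions below are used only in the analysis.

### 3.3 A target network

**Separating the prize scales.** We use the shifting technique [8]. Classify the terminals by $\lfloor\log_\theta\pi(v)\rfloor$ modulo $\lceil1/\delta\rceil$, and ignore the class of least total prize. The remaining terminals have total prize at least $(1-2\delta)\Pi$. They fall into nonempty groups $G_1,\dots,G_J$, with $J\le n$, such that:

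- prizes within one group differ by a factor of at most $M$;
- each prize in $G_j$ exceeds $\theta$ times each prize in $G_{j-1}$.

**Cutting the optimum.** Take a binary network, rooted at $r$, that serves these terminals at cost at most OPT. Process its nodes from the bottom up. At each node, consider the terminals still attached at or below it. If this set is nonempty and its total prize is at least $K_1$ times its largest prize, detach the subtree as a *piece*.

What remains at the end is one more piece, rooted at $r$. Remove useless leaves, and drop this last piece if it serves nothing. Every piece is $K_1$-usable.

Each node has at most two children, and the children that remain attached did not meet the threshold. So every node of a piece has the following property:
$$\text{the total prize served at or below it is at most $2K_1$ times the largest such prize.}\tag{2}$$

The pieces cost at most OPT in total, and $(1-2\delta)(1-3\delta)(1+\varepsilon)\ge1$. Hence some piece $Q$ satisfies
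$$c(Q)\le(1-3\delta)\pi(Q).\tag{3}$$

### 3.4 The table approximates the target

Call a strand *tame* if:

- its served terminals are exactly the leaves off the spine;
- each spine node has at most one child off the spine;
- each node off the spine has at most two children and satisfies (2).

**Lemma 6.** *Let $S$ be a tame strand of type $(x,y,\lambda,\eta)$ that serves only terminals of $G_1\cup\dots\cup G_j$. After $j(n+1)$ rounds, the entry of this type has net cost at most $\operatorname{net}(S)+2\delta\pi(S)$.*

*Proof.* We use induction on $j$. For $j=0$ the claim is the triangle inequality.

Let $j\ge1$. Suppose $S$ serves $\nu$ terminals of $G_j$, and write $\pi_j(S)$ for their total prize.

**Step 1: few terminals of $G_j$.** Assume $\nu\le\kappa+2K_1M$. We show that after $(j-1)(n+1)+1$ rounds, the entry has net cost at most
$$\operatorname{net}(S)+2\delta\pi(S)-\delta\pi_j(S).\tag{4}$$
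For $\nu=0$ this is the induction hypothesis, so let $\nu\ge1$.

Extend the spine above the root by an edge of length zero. Let $U$ be the union of the paths from the new root to the port and to the $\nu$ terminals of $G_j$. Splitting $U$ at the port and at its branching nodes gives at most $2\nu+1$ vertical paths. Rates are monotone along each of them. Splitting further where the rate changes therefore gives at most $3\ell\nu\le m_0$ paths of constant rate.

These paths are the edges of a skeleton $A$ that serves the $\nu$ terminals. Their rates in $S$ are the nominal rates.

The rest of $S$ consists of subtrees hanging from non-root nodes of $U$, at most one at each node. Assign each subtree to the path that contains the edge above its attachment node. The rates in the subtree are at most the rate of that path. So each path $e$, with its subtrees, is a tame strand $S_e$ that serves only terminals of earlier groups. Moreover,
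$$\operatorname{net}(S)=\sum_e\operatorname{net}(S_e)-\pi(A).$$

Let $\eta'$ be the largest prize in $G_{j-1}$, or $0$ if $j=1$. By induction, the table entries corresponding to the $S_e$, with threshold $\eta'$, have total error at most $2\delta(\pi(S)-\pi_j(S))$. Gluing them along $A$ adds at most
$$3\ell\nu\Gamma\eta'\le\frac{3\ell\Gamma}{\theta}\,\pi_j(S)\le\delta\pi_j(S).$$
This proves (4).

**Step 2: the general case.** We may assume $\nu\ge1$. By (2), each bush contains at most $2K_1M$ terminals of $G_j$.

Walk up the spine and cut $S$ into consecutive tame strands, called *windows*. Close a window as soon as it contains at least $\kappa$ terminals of $G_j$. Each bush goes to exactly one window. There are at most $n+1$ windows, their net costs sum to $\operatorname{net}(S)$, and Step 1 applies to each of them with threshold $\hat\pi(S)$.

In the next $n$ rounds, the algorithm tries concatenating the corresponding entries one at a time. Each concatenation is an application of Lemma 5 with $\eta'=\hat\pi(S)$ and a skeleton that is a two-edge path serving nothing. Its error is
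$$2\Gamma\hat\pi(S)\le\delta\kappa\,\hat\pi(S)/M .$$
This is at most $\delta$ times the $G_j$-prize of any window other than the last. So the concatenation errors total at most $\delta\pi_j(S)$. Adding this to the sum of (4) over all windows proves the lemma. ∎

To finish, make $Q$ a tame strand by adding a new root at the same point as its old root. The new root is also the port. Take $\lambda$ to be the largest rate and $\eta=\hat\pi(Q)$.

By Lemma 6 and (3), the final entry $N$ of this type has net cost at most $-\delta\pi(Q)$. Hence $c(N)\le\pi(N)$ and $\pi(N)\ge\delta\pi(Q)>0$. If $Q$ is rooted at $r$, then so is $N$. Otherwise
$$\pi(N)\ge\delta K_1\hat\pi(Q)\ge K\hat\pi(N).$$
In both cases $N$ is good, a contradiction. This proves Theorem 3. ∎

## 4. Many levels: proof of Theorem 1

### 4.1 A bounded set of rates

Suppose the rates belong to a list $1\le w_1<\dots<w_\ell\le\Lambda$, where $\ell$ and $\Lambda$ are constants. Put $w_0=0$ and
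$$a=\max_i\frac1{w_i}\sum_{j\le i}(w_j-w_{j-1})H_{i-j+2}
=\max_i\Big(\frac32+\sum_{j<i}\frac{w_j}{(i-j+2)\,w_i}\Big).\tag{5}$$
We verify the hypotheses of Lemma 4 for this $a$, with $K=1/\varepsilon$.

A state gives each terminal $v$ a *parent* in $R\cup\{r\}$ and a *route* $P_v$. The route is a set of metric edges that joins $v$ to its parent. Routes may share edges, and parallel copies of an edge count as distinct. The parent pointers must form a tree rooted at $r$. A parent must have at least the rate of its child, where $w(r)=\infty$.

Let $n_e(t)$ be the number of terminals $v$ with $e\in P_v$ and $w(v)\ge t$. Define
$$\Psi=\sum_e d(e)\int_0^\infty H_{n_e(t)}\,dt,\qquad
\pi(v)=\sum_{e\in P_v}d(e)\int_0^{w(v)}\frac{dt}{n_e(t)} .$$
This is the harmonic potential of [6, 12], applied at each rate threshold.

Routing every terminal directly to $r$ gives (S1), because $w(v)d(v,r)\le\mathrm{OPT}$.

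For (S2), give each edge the largest rate of a terminal whose route uses it. The nominal cost is exactly $\pi(R)$, and (N1) applies.

For (S3) we need the following lemma.

**Lemma 7.** *Let $N$ be a network rooted at $s\in R\cup\{r\}$. Suppose it serves a set $Z\not\ni s$ of terminals whose rates are at most $w(s)$. Then we can choose parents for $Z$ in $Z\cup\{s\}$, and routes in $N$, so that:*

- *the parent pointers form a tree rooted at $s$;*
- *each parent has at least the rate of its child;*
- *these routes have potential at most $a\,c(N)$.*

*Proof.* Assume $Z\ne\emptyset$ and make $N$ binary. A node has *class* $i$ if the largest rate served at or below it is $w_i$. Each inner node selects a child of its own class. Let $u(z)$ be the leaf reached from $z$ by following selected children. For each leaf $u$, the nodes $z$ with $u(z)=u$ form a vertical path.

List the terminals of the highest class in depth-first order, and put $s$ at the front of this list.

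For a lower class $j$, a *$j$-branch* is a maximal subtree whose root has class $j$, together with the edge to its parent node $z$. We say that the branch *belongs to* $u(z)$, which has class greater than $j$. Every class-$j$ terminal lies in exactly one $j$-branch.

For each $u$ and $j$, form a list that starts with $u$ and continues with the class-$j$ terminals of the $j$-branches belonging to $u$. Take these branches from the bottom up, and use depth-first order within each branch.

In every list, each member after the first takes its predecessor as its parent. Its route is the path in $N$ between them. The first two assertions follow.

Now consider the edge $e$ above a node $z$ of class $i$.

- No route of class greater than $i$ uses $e$, since neither of its ends is below $e$.
- At most two routes of class $i$ use $e$, since the class-$i$ terminals below $e$ are consecutive in one class-$i$ list.
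- For each $j<i$, at most one route of class $j$ uses $e$. Such a route must come from the list for $u(z)$ and $j$. That list moves monotonically up the vertical path of $u(z)$.

Thus $n_e(t)\le i-j+2$ for $t\in(w_{j-1},w_j]$ and $j\le i$, and $n_e(t)=0$ for $t>w_i$. By (5), the edge contributes at most $a\,w_i\,d(e)$ to the potential. ∎

To prove (S3), let $N$ be $K$-usable. If it is rooted at $r$, put $s=r$. Otherwise, among the terminals of largest rate in $R(N)$, choose $s$ of least depth in the parent tree, and re-root $N$ at $s$ using (N3). No proper ancestor of $s$ in the parent tree belongs to $R(N)$.

Let $Z=R(N)\setminus\{s\}$. Usability gives $\pi(Z)\ge(1-\varepsilon)\pi(N)$. Replace the parents and routes of $Z$ by those from Lemma 7, using fresh copies of the edges.

The result is a state. Indeed, the pointers from $Z$ lead to $s$, whose path to $r$ is unchanged. Every other terminal follows old pointers until it reaches $Z$ or $r$.

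Since $H_m-H_{m-q}\ge q/m$ for $0\le q\le m$ and $m\ge1$, deleting the old routes lowers $\Psi$ by at least $\pi(Z)$. The new routes add at most $a\,c(N)$. This proves (S3).

Lemma 4 now gives ratio $a+O(\varepsilon)$. For $w_j=j$, formula (5) gives $a=(H_2+\dots+H_{\ell+1})/\ell$. This proves Theorem 1(b).

### 4.2 Arbitrary rates

**Rounding.** As in [4], round each rate up to the grid $\{(3/2)^{i+\xi}:i\in\mathbb Z\}$, with $\xi$ uniform in $[0,1)$. The expected cost of a fixed optimal tree grows by the factor
$$\int_0^1(3/2)^t\,dt=\frac1{2\ln(3/2)} .$$
Sliding a grid down until it contains an original rate only lowers the rounded rates. So one of the $n$ grids $\{w(v)(3/2)^i:i\in\mathbb Z\}$ loses at most this factor. We try them all.

**Splitting.** Let $b=\lceil2/\varepsilon\rceil$. Partition the grid into intervals of $b$ consecutive values, trying all $b$ shifts. Solve the instance formed by the terminals of each interval separately, with root $r$. Combine the solutions by (N1).

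To bound the loss, restrict an optimal tree of the rounded instance to the terminals of each interval. Consider an edge of rate $w$. It has rate $0$ in higher intervals and rate at most $w$ in its own interval. In each lower interval, its rate is at most the top value of that interval.

A given grid value is a top value for exactly one shift. Averaged over the shifts, the lower intervals therefore contribute at most
$$\frac wb\sum_{j\ge1}(2/3)^j\le\varepsilon w .$$
So for some shift, the optima of the separate instances sum to at most $1+\varepsilon$ times the rounded optimum.

**The ratio.** After scaling, Section 4.1 applies to each interval, with
$$a\le\frac32+\sum_{j\ge1}\frac{(2/3)^j}{j+2}
=\frac32+\frac94\Big(\ln3-\frac23-\frac29\Big)=\frac94\ln3-\frac12 .$$
Multiplying by $1/(2\ln(3/2))$ gives $\beta$. This proves Theorem 1(a). ∎

## 5. One level: proof of Theorem 2

In this section all rates are $1$.

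### 5.1 Blocks and their potential

Put $m=\lceil1/\varepsilon\rceil$ and $k=2^m$. A *block* is a pair $(X,Y)$ with $Y\subsetneq X\subseteq R\cup\{r\}$ and $|X|\le k$.

Let $g_X(Y)$ be the least length of an edge set that joins every vertex of $Y$ to some vertex of $X\setminus Y$. After contracting $X\setminus Y$, this is a Steiner tree problem with at most $k$ terminals. So it can be solved in polynomial time.

Define $\psi_X(\emptyset)=0$. For $Y\neq\emptyset$, define recursively
$$\psi_X(Y)=\min_{\substack{\pi\in\mathbb R_{\ge0}^{Y}\\ \pi(Y)\ge g_X(Y)}}\ \ \max_{\emptyset\ne Z\subseteq Y}\ \big(\pi(Z)+\psi_X(Y\setminus Z)\big).\tag{6}$$
The value and a minimizer are obtained by solving a constant number of linear programs of constant size. The minimizer gives the *prizes* of the block. They satisfy
$$\psi_X(Y\setminus Z)\le\psi_X(Y)-\pi(Z)\qquad\text{for all }Z\subseteq Y.\tag{7}$$

**Proposition 8.** *If a tree of length $c$ spans $X$, then $\psi_X(Y)\le\alpha c$ for every $Y\subsetneq X$.*

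We first deduce Theorem 2, and then prove the proposition.

### 5.2 The local search

We use the decomposition theorem of Borchers and Du [2], in the following constructive form.

> Given a tree of length $c$ spanning a set $S$, one can compute in polynomial time subsets of $S$, each of size at most $2^m$, that form a connected hypergraph on $S$ and are spanned by trees of total length at most $(1+1/m)c$.

We recall the construction. Make the tree a full binary tree with leaf set $S$. From each inner node, take the path that goes left once and then right until it reaches a leaf. These paths are edge-disjoint. Split the tree at the inner nodes whose depth lies in a given residue class modulo $m$, and extend each part by the paths from its bottom nodes. For the best residue class, the extensions have total length at most $c/m$.

A state is a sequence of blocks $(X_1,Y_1),(X_2,Y_2),\dots$ in which the sets $Y_i$ partition $R$ and
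$$X_i\setminus Y_i\subseteq\{r\}\cup Y_1\cup\dots\cup Y_{i-1}.\tag{8}$$
Its potential is $\Psi=\sum_i\psi_{X_i}(Y_i)$. A terminal in $Y_i$ takes its prize from block $i$.

The blocks $(\{r,v\},\{v\})$ for $v\in R$ give (S1).

By (8), the edge sets attaining the values $g_{X_i}(Y_i)$ together connect $R$ to $r$. Their total length is at most $\pi(R)$. This gives (S2).

For (S3), take $K=k/\varepsilon$ and let $N$ be $K$-usable.

- If $N$ is rooted at $r$, put $i=0$, $s=r$ and $Z=R(N)$.
- Otherwise, let $i$ be the first index such that $Y_i$ meets $R(N)$. Choose $s\in Y_i\cap R(N)$, and put $Z=R(N)\setminus Y_i$.

In the second case we forfeit prizes totalling at most $k\hat\pi(N)$. So in both cases $\pi(Z)\ge(1-\varepsilon)\pi(N)$.

The set $Z\cup\{s\}$ is spanned by a subtree of $N$ of length at most $c(N)$. Apply the Borchers–Du theorem to it. Order the resulting sets so that each contains $s$ or meets an earlier set. Turn each set $X$ into a block $(X,Y)$, where $Y$ consists of the vertices of $X\setminus\{s\}$ that lie in no earlier set. These sets $Y$ partition $Z$.

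Insert the new blocks immediately after position $i$. In every later old block, replace $Y_j$ by $Y_j\setminus Z$ and leave $X_j$ unchanged. Discard blocks whose set $Y$ is empty.

Every terminal of $Z$ has moved to an earlier position, ahead of its old block. So (8) still holds. By (7), the old blocks lose potential at least $\pi(Z)$. By Proposition 8, the new blocks have potential at most $(1+\varepsilon)\alpha\,c(N)$.

Thus (S3) holds with $a=(1+\varepsilon)\alpha$, and Lemma 4 gives Theorem 2.

### 5.3 Bounding the potential by submodular functions

Fix $X$ and a nonempty set $Y_0\subsetneq X$, and drop the subscript $X$. Let $A_p$ be a random subset of $Y_0$ that contains each element independently with probability $p$.

**Lemma 9.** *Let $f_1,\dots,f_q$ be monotone submodular functions on the subsets of $Y_0$, with $f_i(\emptyset)=0$ and $f_i\ge g$. Put $F_i(Y,p)=\mathbb E\,f_i(Y\cap A_p)$. Then for all $Y\subseteq Y_0$,*
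$$\psi(Y)\le\Phi(Y):=\int_0^1\min_iF_i(Y,p)\,\frac{dp}{p}.$$

For a single function, $\Phi$ is the potential of Hart and Mas-Colell [7]. The lemma allows the function to depend on $p$.

*Proof.* We use induction on $|Y|$, the case $Y=\emptyset$ being trivial.

Each $F_i(Y,p)$ is a polynomial in $p$ that vanishes at $0$. So for our fixed $Y$ we can choose a minimizing index $i(p)$ that is constant on each of finitely many intervals. Define
$$G(Y')=\int_0^1F_{i(p)}(Y',p)\,\frac{dp}p\qquad(Y'\subseteq Y).$$
The function $G$ is monotone and submodular. It satisfies $G\ge\Phi$ and $G(Y)=\Phi(Y)$.

Put $\pi(v)=G(Y)-G(Y\setminus\{v\})\ge0$. The expectation defining $F_i$ is multilinear in the inclusion probabilities of the elements, so
$$\sum_{v\in Y}\big(F_i(Y,p)-F_i(Y\setminus\{v\},p)\big)=p\,\partial_pF_i(Y,p).$$
The function $p\mapsto\min_iF_i(Y,p)$ is continuous and piecewise polynomial. Hence
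$$\pi(Y)=\int_0^1\frac{d}{dp}\min_iF_i(Y,p)\,dp=\min_if_i(Y)\ge g(Y).$$
So $\pi$ is feasible in (6).

For nonempty $Z\subseteq Y$, submodularity gives $\pi(Z)\le G(Y)-G(Y\setminus Z)$. Induction gives $\psi(Y\setminus Z)\le\Phi(Y\setminus Z)\le G(Y\setminus Z)$. Adding these inequalities shows that the maximum in (6) is at most $G(Y)=\Phi(Y)$. ∎

### 5.4 Three upper bounds on $g$

Let $T$ be a tree of length $c$ spanning $X$, and choose $s\in X\setminus Y_0$. By pruning, shortcutting and adding edges of length zero, we may assume the following:

- $T$ is rooted at $s$, and $s$ has exactly one child;
- every other inner node has exactly two children;
- the leaves are exactly $Y_0$.

We may also assume that all edge lengths are positive, by lengthening the edges slightly and passing to the limit at the end. From now on, distances are measured in $T$.

For a node $z\neq s$, let $c_z$ be the length of the edge above $z$. Let $h_z$ be the distance from $z$ to a nearest leaf at or below it. Put
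$$L_z=\min(c_z,h_z),\qquad L=\sum_{z\ne s}L_z .$$
The quantity $L$ plays a role similar to the *loss* in [11].

Given $Y\subseteq Y_0$, call the terminals of $Y$ *live* and those of $(Y_0\setminus Y)\cup\{s\}$ *dead*. Any subgraph of $T$ that joins every live terminal to a dead one has length at least $g(Y)$.

We construct three functions that satisfy the hypotheses of Lemma 9 and the bounds
$$F_1(Y_0,p)\le(2c-L)p,\qquad F_2(Y_0,p)\le\frac{2p}{1+p}\,c,\qquad F_3(Y_0,p)\le L+(c-L)p.\tag{9}$$

#### The function $f_1$

View $T$ as a union of line segments. Let $\mu$ be the measure that has density $1$ on the lowest $L_z$ units of the edge above each $z$, and density $2$ elsewhere. Then $\mu(T)=2c-L$.

Assign each point of $T$ to a nearest terminal in $Y_0\cup\{s\}$, breaking ties by a fixed order. Let $f_1(Y)$ be the measure of the set of points assigned to $Y$. This function is nonnegative and additive, so the first bound in (9) holds. We must show that $f_1\ge g$.

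Let $\Omega$ be a connected component of the set of points assigned to live terminals, and suppose that $\Omega$ contains a terminal. Each terminal is assigned to itself. So every terminal in $\Omega$ is live, and every live terminal lies in some such component.

Let $W\subseteq\Omega$ be the minimal subtree that contains the terminals in $\Omega$, and write $|W|$ for its length. Let $D$ be the distance from $W$ to the nearest dead terminal. It suffices to prove
$$|W|+D\le\mu(\Omega),\tag{10}$$
because summing (10) over the components gives $g(Y)\le f_1(Y)$.

For a node $z$ of $W$, let $T_z$ be the subtree rooted at $z$. Let $b_z\ge h_z$ be the distance from $z$ to the nearest terminal in $\Omega\cap T_z$. Put
$$\sigma_z=\mu(\Omega\cap T_z)-|W\cap T_z| .$$
We use the following observation:
$$\text{every point at distance less than $(D-b_z)/2$ from $z$ lies in $\Omega$.}\tag{11}$$
Indeed, such a point is at distance less than $(D+b_z)/2$ from a live terminal and more than $(D+b_z)/2$ from every dead terminal. If there are any such points, they form a connected set containing $z$.

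*Claim.* If $z$ is a leaf or has both children in $W$, then $\sigma_z\ge\min(2b_z,D)$. If $z$ has exactly one child in $W$, then $\sigma_z\ge D/2$.

We prove the claim from the bottom up. At a leaf, $b_z=\sigma_z=0$.

Let $y$ be a child of $z$ that lies in $W$. By induction, $\sigma_y\ge\min(2b_y,D/2)$. The edge above $y$ has measure $2c_y-L_y$, and $c_y-L_y\ge\max(0,c_y-b_y)$. So the branch through $y$ contributes to $\sigma_z$ the amount
$$\sigma_y+c_y-L_y\ \ge\ \min(b_y+c_y,\,D/2)\ \ge\ \min(b_z,\,D/2).$$
If both children of $z$ are in $W$, this proves the claim.

Otherwise, the other branch has no leaf in $\Omega$. Follow a path from $z$ to one of its leaves. By (11), this branch contributes at least $\max(0,(D-b_z)/2)$. The two contributions sum to at least $D/2$. This proves the claim.

Now let $z$ be the top node of $W$. It is a leaf or has both children in $W$. If $2b_z\ge D$, then the claim gives (10).

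Otherwise $\sigma_z\ge2b_z$. Put $\xi=(D-b_z)/2$. By (11), all points outside $T_z$ at distance less than $\xi$ from $z$ lie in $\Omega$. None of them is a terminal, since all terminals in $\Omega$ lie in $T_z$. Consider the points outside $T_z$ at distance $t\in(0,\xi)$ from $z$.

- If $t<c_z$, there is one such point. Its density is $2$ unless $t\le L_z$.
- If $t>c_z$, there are at least two such points, because the tree branches at the parent of $z$ and no branch ends within distance $t$.

So $\mu(\Omega\setminus T_z)\ge2\xi-L_z\ge D-2b_z$. Adding $\sigma_z\ge2b_z$ proves (10).

#### The function $f_2$

This is the random witness tree of Byrka et al. [3].

Each inner node other than $s$ selects one of its two children, uniformly and independently. Let $\phi(z)$ be the leaf reached from $z$ by following selected children, and put $\phi(s)=s$. For a leaf $v$, let $z$ be its lowest ancestor with $\phi(z)\ne v$. Let $P_v$ be the path from $v$ through $z$ to $\phi(z)$.

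Following these paths in succession leads from any leaf to $s$, since the turning points move strictly upward. So $\bigcup_{v\in Y}P_v$ joins every live terminal to a dead one. Let $f_2(Y)$ be the expected length of this union. Then $f_2\ge g$, and $f_2$ is monotone and submodular.

Suppose a given edge lies on $\nu$ of the paths $P_v$. Exactly one of them traverses it upward. For at least $j$ paths to traverse it downward, the $j$ nearest nodes above the edge must all select the child leading toward it. Hence $\Pr[\nu>j]\le2^{-j}$.

The probability that the edge lies in $\bigcup_{v\in A_p}P_v$ is therefore
$$\mathbb E\big[1-(1-p)^\nu\big]=\sum_{j\ge0}p(1-p)^j\Pr[\nu>j]\le\frac{2p}{1+p}.$$
This is the second bound in (9).

#### The function $f_3$

For each node $z\ne s$, fix a nearest leaf $v_z$ at or below it. Put $f_3(\emptyset)=0$ and
$$f_3(Y)=L+\sum_{z:\,v_z\in Y}(c_z-L_z)\qquad(Y\neq\emptyset).$$
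This function is monotone and submodular, and it satisfies the third bound in (9).

To see that $f_3\ge g$, make one purchase for each node $z\ne s$.

- If $v_z$ is live, buy the edge above $z$, at cost $c_z$.
- If $v_z$ is dead, buy the shorter of that edge and the path from $z$ to $v_z$, at cost $L_z$.

Every node other than $s$ is then joined to its parent or to a dead terminal. By induction from the root, every node is joined to a dead terminal. For $Y\neq\emptyset$, the total cost is at most $f_3(Y)$.

### 5.5 Proof of Proposition 8

Let $p_0=\ln2-\frac12$. In Lemma 9, use $f_1$ on $[0,p_0]$, $f_2$ on $[p_0,\frac12]$, and $f_3$ on $[\frac12,1]$. By (9),
$$
\begin{aligned}
\psi(Y_0)&\le\int_0^{p_0}(2c-L)\,dp+\int_{p_0}^{1/2}\frac{2c}{1+p}\,dp+\int_{1/2}^1\Big(\frac Lp+c-L\Big)dp\\[2pt]
&=c\Big(2p_0+2\ln\frac{3/2}{1+p_0}+\frac12\Big)+L\Big(\ln2-\frac12-p_0\Big)\\[2pt]
&=c\Big(\ln4-\frac12+2\ln\frac3{1+\ln4}\Big)=\alpha c .
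\end{aligned}
$$
This proves Proposition 8 and completes the proof of Theorem 2. ∎

## References

1. R. Ahmed, P. Angelini, F. Darabi Sahneh, A. Efrat, D. Glickenstein, M. Gronemann, N. Heinsohn, S. G. Kobourov, R. Spence, J. Watkins and A. Wolff. Multi-level Steiner trees. arXiv:1804.02627.
2. A. Borchers and D.-Z. Du. The $k$-Steiner ratio in graphs. *SIAM J. Comput.* 26 (1997).
3. J. Byrka, F. Grandoni, T. Rothvoß and L. Sanità. Steiner tree approximation via iterative randomized rounding. *J. ACM* 60 (2013).
4. M. Charikar, J. Naor and B. Schieber. Resource optimization in QoS multicast routing of real-time multimedia. *IEEE/ACM Trans. Networking* 12 (2004).
5. F. Darabi Sahneh, S. Kobourov and R. Spence. Approximation algorithms for priority Steiner tree problems. arXiv:2108.13544.
6. M. X. Goemans, N. Olver, T. Rothvoß and R. Zenklusen. Matroids and integrality gaps for hypergraphic Steiner tree relaxations. *STOC* 2012.
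7. S. Hart and A. Mas-Colell. Potential, value, and consistency. *Econometrica* 57 (1989).
8. D. S. Hochbaum and W. Maass. Approximation schemes for covering and packing problems in image processing and VLSI. *J. ACM* 32 (1985).
9. M. Karpinski, I. I. Măndoiu, A. Olshevsky and A. Zelikovsky. Improved approximation algorithms for the quality of service multicast tree problem. *Algorithmica* 42 (2005).
10. E. Perner. Pairwise reconnection for uniform cost-distance Steiner trees. arXiv:2611.09374.
11. G. Robins and A. Zelikovsky. Tighter bounds for graph Steiner tree approximation. *SIAM J. Discrete Math.* 19 (2005).
12. V. Traub and R. Zenklusen. Local search for weighted tree augmentation and Steiner tree. *SODA* 2022; arXiv:2107.07403.
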